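\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{prop}{Proposition}
\newcommand{\E}{{\rm E}}
\newcommand{\PP}{{\rm P}}
\newcommand{\N}{{\cal N}}
\newcommand{\A}{{\cal A}}
\begin{document}

\begin{center}{\large\bf Vicious walkers and the facet edge of the Ising crystal}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{3mm}

{\small
\begin{quote}
The steps bordering a facet in the three-dimensional Ising model are shown to have the statistics of the soft edge of the GUE, at fixed low temperature. The setting is a long crystal edge of width $L$, formed from order $L$ steps and held in equilibrium by a field of order $1/L$. On the scales $L^{1/3}$ across the steps and $L^{2/3}$ along them, the outermost steps converge to the Airy line ensemble, up to a common translation. In particular the displacements of the facet boundary are those of the Airy$_2$ process.
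\end{quote}
}

Vicious walkers were proposed by Fisher \cite{Fi84} to describe line defects which cannot cross, such as the steps on a crystal surface. Forrester \cite{Fo99} showed that the extreme displacements in a packed system of random turns walkers follow the soft edge law of the GUE, with fluctuation exponent $1/3$, and noted the connection with the terrace-step-kink model. Ferrari and Spohn \cite{FS03} obtained the Airy$_2$ process at the facet boundary of the Ising corner at zero temperature, where the steps are free fermions. This behaviour was predicted to be universal in \cite{FPS04}. For the three-dimensional Ising model at positive temperature it is the main conjecture of Ferrari and Shlosman \cite{FS23}. It has been established for effective models of ordered paths \cite{IVW18,FS23,DS25}, and at the frozen boundary of alternating sign matrices \cite{Li26}. Related recent work treats the $3/2$ law for the shape near a facet of a non-integrable dimer model \cite{GMRT26}, and Gaussian fluctuations of Ising interfaces \cite{LL26}. At positive temperature the Ising steps have overhangs and interact through the bulk, and no determinantal formula is known for them.

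We consider the following Ising crystal. Spins $\sigma=\pm1$ occupy unit cubes with integer centres $(x,t,z)$. The coordinate $t$ runs along the crystal edge and has period $T=L^{10}$. With $u=x-z$, the cross-section is $|u|\le L+1$, $|x+z|\le L^2+1$. Cubes with $|u|\ge L$ (the left and right walls) or $|x+z|\ge L^2$ are frozen to $\omega$, where $\omega=+$ if $x\le0$ and $z\le0$, and $\omega=-$ otherwise. A {\it face} of $\sigma$ is a unit square between unequal spins, and $\sigma$ has weight
$$
W(\sigma)=\epsilon^{\#{\rm faces}}\,e^{\lambda\sum\sigma},\qquad \epsilon=e^{-2\beta},\quad\lambda=a/L .
$$
Here $a$ is fixed and larger than an absolute constant $a_0$, and $\beta\ge\beta_0(a)$ is fixed. The field presses the $+$ phase into a wedge, with a horizontal facet, a vertical facet, and a rounded edge between them. We call the plane $z=1-k$ {\it layer} $k$, and a plane of constant $t$ a {\it slice}. The position $\xi_k(t)$ of step $k$ is the threshold $\xi$ for which the pattern ``$+$ for $x\le\xi$, $-$ for $x>\xi$'' has fewest disagreements with $\sigma$ in layer $k$ of slice $t$; in case of a tie take the least. Thus $\xi_1$ is the boundary of the horizontal facet.

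Two properties of these steps are the subject of this Letter. The first is that on the scales $L^{1/3}$ and $L^{2/3}$ they are vicious Brownian walkers in a linear potential (Proposition \ref{p5}). The second is that, for constants $c_1,c_2>0$ depending on $a$ and $\beta$,
\begin{equation}\label{main}
\Big(\frac{\xi_1(0)-\xi_k(\lfloor c_2L^{2/3}s\rfloor)}{c_1L^{1/3}}\Big)_{k\ge1,\,s\in\mathbb R}
\ \longrightarrow\ \big(\A_k(s)-\A_1(0)\big)_{k\ge1,\,s\in\mathbb R}
\end{equation}
in distribution (Proposition \ref{p6}). Here $\A_1>\A_2>\cdots$ is the stationary Airy line ensemble \cite{PS02,CH14}. The proof needs no fine information about the order $L$ steps in the rounded part. Reflection positivity bounds their effect on the outer steps, and an exchange of clusters with flat interfaces detaches the outer steps from them.

Throughout, $r=(\log L)^{16}$, and $\delta$ denotes any quantity bounded by $C(a)\epsilon^c$ with $c>0$. Constants $C$ are absolute until random walks are introduced, and may then depend on $a$ and $\beta$. Dependence on the number $K$ of steps considered is shown by writing $C_K$. An event is {\it typical} if it fails with probability $O(L^{-m})$ for every $m$.

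\medskip
We begin with the geometry. A face normal to $x$ or $z$ is {\it forward} if its $+$ spin is on the side of the smaller coordinate, and {\it backward} otherwise. Forward faces normal to $x$ are {\it risers}, and those normal to $z$ are {\it treads}. Faces normal to $t$ are {\it kinks}. Kinks and backward faces are {\it bad}. Connectedness refers to closed sets, and there are at most $C^n$ connected sets of $n$ faces through a given point. The {\it shadow} of a set is its image under $(x,t,z)\mapsto(u,t)$. A face which is not a kink has a unit square as its shadow, called a {\it cell}.

The component of the faces which reaches the frozen boundary faces is the interface $I$. The other components are bubbles. Write $\sigma_I$ for the configuration whose faces are $I$. Since lines in the $x$ direction have length $O(L)$, a bubble of $n$ faces encloses at most $CLn$ cubes. The bubbles in either phase therefore form a hard-core gas with activities at most $(\epsilon e^{Ca})^n$ \cite[Ch.~7]{FV17}.

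We use the cluster expansion \cite{KP86} in the following form. Suppose the objects of a hard-core gas have connected supports, and those with support $G$ have total activity at most $\delta^{|G|}$. Then the logarithm of the partition function of the objects avoiding a given set is a sum over connected $G$ avoiding that set. The term of $G$ is at most $\delta^{|G|}$ in modulus and involves only objects inside $G$. Sharing each term equally among the cubes adjoining $G$, we find that the configurations with interface $I$ have total weight
\begin{equation}\label{wi}
W_0\,\epsilon^{|I|}\exp\Big(\sum_{c:\,\sigma_I(c)=+}h(c)+\sum_{G\ {\rm touching}\ I}\Phi(G,I)\Big).
\end{equation}
Here $W_0$ does not depend on the boundary condition, and $\lambda\le h(c)\le3\lambda$. The term $\Phi(G,I)$ is at most $\delta^{|G|}$ in modulus and depends only on the faces of $I$ touching $G$.

The volume is polynomial in $L$, so in every such expansion we may discard the sets with $|G|>r$, at the cost of a factor $1+o(1)$. After this, (\ref{wi}) is covariant under translations by $(1,0,1)$ for {\it confined} interfaces, meaning those within $|z|\le L^2/8$. For these $h(c)$ is an even function $h(u)$, equal to a constant $h$ when $|u|\le0.9L$. By termwise differentiation in $\lambda$, $hL$ has a positive limit.

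\medskip
The first task is a Peierls bound for bad faces. This cannot be had by local erasure, as a tilted interface has many ground states. We use instead the chessboard method \cite{FILS78}. The partition function is $Z={\rm Tr}\,({\sf K}^{1/2}{\sf D}{\sf K}^{1/2})^T$. Here ${\sf D}$ is the diagonal weight of a slice, and ${\sf K}=\prod_c(1+\epsilon{\sf X}_c)$ with ${\sf X}_c$ the flip of the free spin $c$. For an event $A$ concerning one slice put
$$
q(A)=\PP(A\mbox{ holds in every slice})^{1/T}.
$$
This is the Schatten $T$-norm of ${\sf K}^{1/2}{\sf D}1_A{\sf K}^{1/2}$ divided by $Z^{1/T}$, so it is subadditive in $A$. Requiring a kink at $c$ inserts the operator $\epsilon{\sf X}_c/(1+\epsilon{\sf X}_c)$, of norm at most $2\epsilon$. H\"older's inequality for traces gives
\begin{equation}\label{ho}
\PP(A_t\mbox{ holds in slice }t\mbox{ for all }t,\mbox{ and }m\mbox{ given kinks occur})\le(2\epsilon)^m\prod_tq(A_t).
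\end{equation}
The same argument applies after conditioning on a fixed event in every slice.

Within a slice, call the component joining the two walls the {\it profile}, and the other components {\it rings}. If given rings with $n$ faces in all occur in every slice, we can reverse the spins they enclose without altering the profiles. This event therefore has $q\le\delta^n$. A {\it handle} is a component of the union of all rings and kinks. By (\ref{ho}) a given handle $G$ occurs with probability at most $\delta^{|G|}$. This remains true after conditioning on a property of the profile in every slice.

For a set $U$ of cells in a slice, let the excess $e(U)$ be the number of profile faces over $U$, minus $|U|$. It is twice the number of backward faces among them. Suppose every profile has total excess at least $s\ge L$. Then $I$ has at least $sT$ more faces than the perfect wedge, and these form a fixed fraction of $|I|$. Summing (\ref{wi}) gives
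\begin{equation}\label{cr}
q(\mbox{total excess}\ge s)\le\delta^s\qquad(s\ge L).
\end{equation}
So typically $I$ lies within $|z|\le CL$.

Let $Z(i,j)$ be the partition function with the spins on the left and right walls translated by $i(1,0,1)$ and $j(1,0,1)$, where $|i|,|j|\le CL$. The bounds just given apply to $Z(j,j)$, so that $Z(j,j)\le2e^{jTH}Z$ with $H=\sum_uh(u)$. The four functions inequality \cite{AD78} gives $Z(j,0)Z(0,j)\le Z(j,j)Z(0,0)$. The factors on the left are equal by the symmetry $x\leftrightarrow z$. Hence
\begin{equation}\label{sh}
Z(0,j)\le2e^{jTH/2}Z .
\end{equation}

Now let $B$ be a set of backward faces on the profile of a slice, or else a single riser on it with $u\le-L/2$. Consider the sets $U$ which contain the cells of $B$ and have such a cell in each of their maximal intervals. Choose one which maximizes $e(U)-|U|$. Then $|U|\le e(U)+1$, and any interval of $s$ cells outside $U$ and adjoining it has excess at most $s$. In particular the cells adjoining $U$ carry one face each. Call the faces over $U$ and these cells the {\it pattern}. It has $n\le4e(U)+3$ faces. Each of its components meets $B$, so there are at most $C^n$ patterns of this size. Let $A$ be the event that the profile has a given pattern, obeys the stated bound on adjoining intervals, and has total excess at most $L$.

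Condition on $A$ in every slice. At most half the cells of an adjoining interval are multiply covered. So a profile face whose shadow is at distance $s$ from that of the pattern lies within distance $C_0(s+1)$ of the pattern itself. Put
$$
Q=\sum_Ge^{4C_0|G|-d(G)},
$$
summed over handles, with $d(G)$ the distance from $G$ to the pattern. Its conditional mean is at most $\delta nT$. With conditional probability at least $1/3$ we thus have $Q\le\delta nT$, and $I$ within $|z|\le CL$.

For such $I$ we modify $\sigma_I$, working from left to right and treating all slices alike. Over each interval of $U$, overwrite the planes $u={\rm const}$ bounding its cells, so as to produce a flat run of treads continuing the face on its left. Translate the planes which follow by the multiple of $(1,0,1)$ that continues this run. The right wall ends up translated by some $j$ with $|j|\le n$, determined by the pattern. Let $I'$ be the interface of the result.

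The pattern loses $e(U)T$ faces. Any other face which is lost belongs to a handle whose shadow meets that of the pattern. Any other face which is created adjoins a cube enclosed by a ring of such a handle, on the first or last overwritten plane of an interval. There are at most $CQ$ faces of either kind. Moreover $I$ is determined by $I'$ and the list of these handles. They have $d(G)\le C|G|$ and total size at most $nT$, so there are at most $C^{nT}$ lists. The terms $\Phi$ are merely translated, unless $G$ reaches the shadow of the pattern or an altered face, so their sum changes by at most $C(nT+Q)$. From (\ref{wi}) and (\ref{sh}),
$$
q(A)\le C^n\epsilon^{e(U)}e^{jH/2-v},
$$
where $vT$ is the increase in $\sum h(c)$, computed without the handles.

In all cases $|j|H+|v|\le Can$, so $q(A)\le\delta^{e(U)}$ when $e(U)>0$. If $e(U)=0$, then $U$ is the cell of the single riser and everything to its right is raised by $j=1$. Then $v\ge H/2+a/4$ and $q(A)\le Ce^{-a/4}$. We now sum over patterns and use (\ref{cr}). Of any set of backward faces in a slice, at least half lie on the profile or at least half lie on rings. So (\ref{ho}) yields the required bound.

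\begin{prop}\label{p1}
Any $m$ prescribed bad faces all occur with probability at most $\delta^m$. Any $m$ prescribed risers, in different slices and with $u\le-L/2$, all occur with probability at most $(Ce^{-a/4}+\delta)^m$.
\end{prop}

We next deduce that $\sigma$ is a staircase, apart from a sparse set of errors. A set $\N$ of cubes is {\it sparse} if every connected set $A$ of at least $r$ cubes has $|A\cap\N|\le\eta|A|$, where $\eta$ is a small absolute constant. We will form unions of a bounded number of sparse sets, and $\eta$ is taken small enough that these too may be called sparse.

Our source of sparse sets is a greedy lattice animal estimate, in the manner of \cite{CGGK93}. Consider a random family of balls, where a ball of size $R=1,2,\dots$ has radius $CR^2$. Suppose that prescribed distinct balls all occur with probability at most $\prod\delta^R$. Then typically
\begin{equation}\label{ga}
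\sum_{\rm balls}|A\cap{\rm ball}|\le\eta|A|\quad\mbox{for every connected }A\mbox{ with }|A|\ge r.
\end{equation}
Indeed, if (\ref{ga}) fails, then for some $R$ the set $A$ meets $j\ge\eta|A|/(CR^8)$ balls of size $R$. List their centres in the order of a tour around $A$. The successive distances sum to at most $CR^8j/\eta$, so for a given starting cube there are at most $(CR^8/\eta)^{3j}$ lists. Each has probability at most $\delta^{Rj}$. Since $Rj\ge r^{1/8}/C$, the claim follows on summing.

Let $\N_0$ consist of the cubes within distance $|G|$ of some connected set $G$ of faces, at least a quarter of which are bad. Select disjoint sets $G$ greedily, in order of decreasing size. By Proposition \ref{p1} and (\ref{ga}), applied to balls about the selected sets, $\N_0$ is typically sparse. In that case every such $G$ has at most $Cr$ faces.

Resolve the faces within a layer into oriented non-crossing loops. An arc of such a loop is at least a quarter bad if its net advance in $t$ is at most half its length. Hence every loop is short and has its interior in $\N_0$, with one exception. This is the loop $\gamma_k$ winding forward around the period, which is present when the two ends of layer $k$ have opposite signs, that is for $1\le k\le L+1$. If $\gamma_k$ crosses a slice more than once, the cubes between and beside the crossings lie in $\N_0$. So off $\N_0$ the spins are $+$ to the left of $\gamma_k$ and $-$ to its right. Sparseness then puts $\xi_k(t)$ within $Cr$ of $\gamma_k$. Also, an arc of $\gamma_k$ which advances $n$ slices has length at most $2n+Cr$.

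The same reasoning applies to the planes $x={\rm const}$. It shows that off $\N_0$ the spins decrease in $z$, and are $-$ for $x>0$. This forces $\xi_k\le Cr$, and orders the $\xi_k$ up to $Cr$. Finally, if $\gamma_1$ reaches $x=-3L/4$, it has an arc of length at most $3n$ advancing $n=\lfloor L/100\rfloor$ slices within $u\le-L/2$. There are at most $L^CC^n$ such arcs, so Proposition \ref{p1} excludes this when $a\ge a_0$.

\begin{prop}\label{p2}
Typically there is a sparse set $\N_0$ which adjoins every bad face, and every riser other than the single crossings of slices by the loops $\gamma_k$. Off $\N_0$ the spins are $+$ to the left of $\gamma_k$ and $-$ to its right, and are constant in the remaining layers. The loop $\gamma_k$ stays within $Cr$ of $\xi_k$. For fixed $k\ge1$ and all $k<j\le L+1$,
\begin{equation}\label{sp}
-\tfrac34L-Cr\le\xi_k\le Cr,\qquad\xi_k\le\xi_j+Cr,\qquad|\xi_k(t)-\xi_k(t')|\le2|t-t'|+Cr .
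\end{equation}
\end{prop}

To relate a step to a random walk we use Dobrushin's walls \cite{Do72}, grouped into aggregates as in \cite{HKZ88,MS95}, but projected along $(1,0,1)$. A device from \cite{DKS92} keeps all weights positive. With $n(G)$ the number of faces of $I$ touching $G$, put $\psi(G)=\exp(\Phi(G,I)+n(G)\delta^{|G|})-1\ge0$. Then
\begin{equation}\label{po}
\exp\sum_G\Phi(G,I)=\prod_{f\in I}e^{-c(f)}\sum_{\cal G}\prod_{G\in\cal G}\psi(G),
\end{equation}
where $0\le c(f)\le\delta$ is constant away from the boundary. We regard the members of $\cal G$ as random {\it decorations} of $I$. Given $I$ they occur independently, with probabilities at most $\delta^{|G|}$.

Discard the treads of $I$ which are alone over their cells. Group the remaining faces and the decorations into {\it aggregates}, according to the components of their shadow. An aggregate, together with the faces over and next to its shadow, is connected in space. This is because $I$ is connected, and each boundary curve of a small neighbourhood of the shadow lifts to a connected curve on $I$. Let $\Gamma$ be the union of the aggregates which wind around the period, and call the others small.

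A small aggregate is erased by making the surface flat over its shadow and translating the enclosed parts along $(1,0,1)$. This operation is reversible, and the sum of $h(c)$ is additive under it. A small aggregate has as many risers as backward faces normal to $x$. So its activity is at most $\delta^n$ if it has $n$ faces, counting those of its decorations. Given $\Gamma$, the small aggregates thus form a hard-core gas which must avoid the shadow of $\Gamma$. Aggregates of size exceeding $r$ are negligible, so the restriction to confined interfaces is immaterial. We expand the probability of this avoidance and apply (\ref{po}) again, with the edges of the shadow in place of faces. The resulting planar decorations are henceforth included in $\Gamma$. Up to a factor $1+o(1)$, any $\Gamma$ within $|z|\le CL$ then has weight proportional to a product of positive local factors, times $\exp\sum h(c)$ taken over the cubes beneath it.

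Nested aggregates of sizes at most $R$ displace the surface by at most $CR^2$. Consequently, given $\Gamma$, the cubes altered by small aggregates and by bubbles are covered by balls to which (\ref{ga}) applies.

For a step which is separate from the others, a {\it cut} is a slice whose midline meets the shadow of just one of its elements, a riser. Consecutive cuts bound a {\it piece}, and pieces may be concatenated freely. Away from the walls their weights are translation invariant. The straight piece of unit duration has weight $1+O(\delta)$. Any other piece has weight at most $\delta^m$, where $m\ge1$ counts its bad faces and the elements of its decorations, and it has at most $Cm$ elements in all. Multiplying by a suitable exponential of the duration therefore turns the weights into a probability law with uniformly exponential tails.

Independent pieces with this law define the {\it free walk} $y(t)$, the position of the last cut at or before time $t$. It has no drift, by the symmetry $t\mapsto-t$. Its variance per unit time $D$ converges to a positive limit, by dominated convergence. A chain of pieces is {\it thin} if they all have diameter at most $Cr$. We fix the scales $\ell\sim c_1L^{1/3}$ and $\tau\sim c_2L^{2/3}$ by
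\begin{equation}\label{sc}
D\tau=2\ell^2,\qquad h\ell\tau=1,
\end{equation}
and ignore rounding to integers.

Separated steps of $\sigma$ are typically thin chains. To see this, add to $\N_0$ a ball about each decoration, centred on a face to which it is attached. By (\ref{ga}) the resulting set $\N$ is typically sparse. Call a riser {\it plain} if it is alone over its cell and does not adjoin $\N$. Group the other elements of $\Gamma$ into {\it knots}, according to the components of their shadow.

As with aggregates, a knot spans a connected set of cubes once we add the faces over and next to its shadow and the balls of its decorations. A fixed fraction of these cubes lies in $\N$, because at least a third of the faces over a multiply covered cell are backward. So every knot has diameter at most $Cr$. It must then adjoin a plain riser, and so some $\gamma_k$. Now apply sparseness to an arc of $\gamma_k$ through $n\ge Cr$ slices, together with the adjoining knots. This shows that these knots meet fewer than $n/2$ of the slices. The remaining slices are cuts.

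Let $\omega_j$ be the flat configuration which is $-$ in layers $k\le j$ and $+$ in the others, and call its surface plane $j$. Let $Z_j$ be the total weight of the confined configurations with boundary condition $\omega_j$. Winding aggregates are negligible in $Z_j$, since here too risers are balanced by backward faces. We have reached the following description.

\begin{prop}\label{p3}
Typically $\Gamma$ lies within $Cr$ of the loops $\gamma_k$, and forms a thin chain along $\gamma_k$ wherever this loop is further than $r^2$ from the others. Suppose instead that the boundary condition imposes a fixed number of steps descending to plane $j$. If these are prescribed disjoint closed thin chains, with positions $y_k(t)$ in $|u|\le0.8L$, then the corresponding confined configurations have total weight
\begin{equation}\label{ch}
Z_j\prod_kp_k\exp\Big(\kappa T+h\sum_ty_k(t)+O(\lambda r^2T)\Big).
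\end{equation}
Here $p_k$ is the product of the probabilities of the pieces of chain $k$, and $\kappa$ is the same for all steps.
\end{prop}

Nothing has been said so far about steps in contact, where the decorations might bind them together. We deal with this by cluster swapping \cite{Sh05}. It gives a pathwise form of the repulsion between steps found in \cite{BEF86}.

Fix $K$. Independently of $\sigma$ and of each other, take confined configurations $\sigma'_j$ with boundary condition $\omega_j$ and law $W/Z_j$, for $j=1,\dots,K$. Put $\rho_0=\sigma$. At stage $j$ consider the cubes where $\rho_{j-1}\ne\sigma'_j$. Join each pair of such cubes which share a square and have equal values of $\sigma_j'$, independently with probability $1-\epsilon^2$. The joint weight of the spins and bonds is invariant under exchanging the two configurations on any of the resulting clusters. Indeed an open bond has weight $1-\epsilon^2$, a closed bond between two such cubes has weight $\epsilon^2$ whatever their spins, and a square with exactly one such cube beside it has weight $\epsilon$.

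Call a cluster {\it high} if it contains a frozen cube above plane $j$, or if it contains no frozen cube and at least half of it lies above that plane. No cluster has frozen cubes on both sides. Exchange the configurations on the high clusters, so that $\sigma'_j$ becomes $\sigma_j$ and $\rho_{j-1}$ becomes $\rho_j$. This map is injective. The configuration $\sigma_j$ has the boundary condition of a single step in layer $j$, while $\sigma^*=\rho_K$ has that of the crystal with $K$ layers removed. Therefore
\begin{equation}\label{sw}
\PP(\sigma_1,\dots,\sigma_K,\sigma^*)\le\frac{W(\sigma^*)}Z\prod_{k=1}^K\frac{W(\sigma_k)}{Z_k}.
\end{equation}

At stage $j$ the configurations are exchanged above plane $j$ and retained below it, except at some cubes in clusters which straddle the plane. Call a cube {\it wrong} if $\sigma'_j\ne\omega_j$ there. Since $\sigma'_j$ is constant on a cluster, an exceptional cube either is wrong, or lies in a cluster at least half of which is wrong. A wrong cube of a straddling cluster lies between plane $j$ and the interface of $\sigma'_j$, or inside a bubble meeting that plane. These cubes are therefore covered by balls centred on plane $j$.

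Balls for different $j$ are distinct and independent, so (\ref{ga}) applies to them all at once, uniformly in $K$. Let $A$ be connected with $|A|\ge r$, and let $U$ be the union of the half-wrong straddling clusters which meet it. Applying (\ref{ga}) to $A\cup U$ gives $|U|\le2\eta(|A|+|U|)$. Hence the exceptional cubes of all stages together are typically sparse.

Off these cubes, $\sigma_k$ equals $\sigma$ in layer $k$, $\sigma'_k$ below it, and $\sigma'_{k-1}$ above it, where $\sigma_0'=\sigma$. So off a sparse set it is a single step along $\gamma_k$. The argument with knots shows that its $\Gamma$ is one thin chain, within $Cr$ of $\xi_k$.

Likewise the position $\xi^*$ of step $K+1$ of $\sigma^*$ is within $Cr$ of $\xi_{K+1}$, and $\sigma^*$ is typically {\it admissible}. By this we mean two things. First, $\xi^*$ obeys the first and last bounds in (\ref{sp}). Second, off a sparse set, $\sigma^*$ is $-$ above plane $K$, and is $+$ at the cubes below it with $x\le\xi^*(t)-Cr$.

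We now reverse the construction, to bound $Z$ from below. Let $\sigma^*$ be admissible. Divide the period into blocks of length $\tau$, and let $o_b$ be the oscillation of $\xi^*$ over block $b$ and its two neighbours. Let $\zeta\le\xi^*$ be the polygon whose value at the junction of two blocks is the minimum of $\xi^*$ over them. In block $b$ it changes by at most $o_b\le C\tau$, and $\xi^*-\zeta\le o_b$.

Take $K$ thin chains, with chain $k$ staying within $\frac14\sqrt\tau$ of $\zeta-(K+1-k)\sqrt\tau$, and within half that distance at the junctions. By exponential tilting, a free walk achieves this over block $b$ with probability at least $\exp(-C-Co_b^2/\tau)$. Closing a chain around the period costs a further factor $e^{-C\tau}$. By (\ref{ch}), the $K$-step configurations $\tilde\sigma$ with such chains have total weight at least $Z_K\,\Xi\,e^{-M}$, where
$$
\Xi=\exp\Big(K\kappa T+Kh\sum_t\xi^*(t)\Big),\qquad M=C_K\sum_b(1+o_b^2/\tau).
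$$
We may keep only those $\tilde\sigma$ whose small aggregates and bubbles alter a sparse set.

Off a sparse set, $\tilde\sigma$ and $\sigma^*$ disagree only in two regions. One is in the top $K$ layers, to the left of the new chains or beside them. The other is below plane $K$, to the right of $\xi^*-Cr$. These regions are at distance at least $\sqrt\tau/C$, so no path of disagreement joins them. Exchange the two configurations on the components of disagreement which contain frozen cubes of the left wall. This preserves the weight and is injective. It produces a configuration with boundary condition $\omega$, and a confined one with boundary condition $\omega_K$. After cancelling $Z_K$,
\begin{equation}\label{lo}
\sum_{\sigma^*\ {\rm admissible}}W(\sigma^*)\,\Xi\,e^{-M}\le Z .
\end{equation}

The estimates (\ref{sw}) and (\ref{lo}) combine as follows. Let $r^3\le n\le L$, and let $f\ge0$ be a function of $K$ paths on $\{0,\dots,n\}$, bounded uniformly in $L$. Let $\hat f$ be its supremum over perturbations of the paths by at most $r^3$. Put $\Lambda(f)=\sup\log\E\,e^{\hat f}$, where the paths are independent free walks and the supremum is over their starting points. Write $f_i$ for $f(\xi_1,\dots,\xi_K)$ evaluated on the $i$th block of length $n$.

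Open each closed chain at a cut, which costs a factor $L^C$, and restart each walk at its first cut in every block. Then (\ref{ch}), (\ref{sw}) and (\ref{lo}) give
$$
\E\Big[1_{\rm typical}\exp\Big(\sum_if_i+h\sum_{k\le K}\sum_t(\xi^*(t)-\xi_k(t))-M\Big)\Big]
\le\exp\Big(\frac Tn\Lambda(f)+\frac T\tau\Big),
$$
since $\lambda r^2=o(1/\tau)$. Jensen's inequality and translation invariance in $t$ now give the comparison we need.

\begin{prop}\label{p4}
Let $o$ be the oscillation of $\xi_{K+1}$ over $[0,3\tau]$. Then
\begin{equation}\label{co}
\frac1n\,\E f(\xi_1,\dots,\xi_K)+h\,\E\big(\xi_{K+1}(0)-\xi_1(0)\big)\le\frac{\Lambda(f)}n+\frac{C_K}\tau\Big(1+\frac{\E\,o^2}\tau\Big).
\end{equation}
\end{prop}

The rest of the crystal enters (\ref{co}) only through $\E\,o^2$. We bound this by the forward-backward martingale method \cite{LZ88,NPSS06}. Let $P$ be the Markov kernel obtained from the transfer matrix by conjugating with its Perron vector. Since ${\rm Tr}\,P^T\ge1$, the probability of a sequence of $T$ slices is at most the product of $P$ over its $T-1$ consecutive pairs. The law of $\sigma$ therefore has relative entropy $O(L^3)$ with respect to the $P$-chain started from the uniform law.

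Let $F(t)$ be the average of $m$ different step positions $\xi_k(t)$, and let $t_0\le L^{1/10}$. By the chain rule, translation invariance and Pinsker's inequality, the conditional mean of $F(t+t_0)$ given the slices in $[t-L,t]$ equals $(P^{t_0}F)(t)$, up to an error of mean square $O(L^{-4})$. By reflection, so does the conditional mean of $F(t-t_0)$ given the slices in $[t,t+L]$. Thus, up to these errors, $F(t+t_0)-F(t-t_0)$ is a forward martingale increment minus a backward one. Doob's inequality and (\ref{sp}) give, for $t_0\le n\le L$,
\begin{equation}\label{lz}
\E\max_{0\le t\le n}|F(t)-F(0)|^2\le\frac{Cn}{t_0}\Big(1+\E|F(t_0)-F(0)|^2\Big)+C(t_0+r)^2 .
\end{equation}

Taking $t_0=1$ gives $\E\,o^2\le Cr^2\tau$ for each fixed $K$. Insert this in (\ref{co}), with $n=t_0=L^{1/10}$ and $f=\min\{1,|F(t_0)-F(0)|^2/9t_0^2\}$. Here $\Lambda(f)\le2\sup\E\hat f$, and we obtain
$$
\E|F(t_0)-F(0)|^2\le Ct_0/m+C_K(r^6+r^2t_0^3/\tau)\le Ct_0/m
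$$
for large $L$. Using (\ref{lz}) again with this $t_0$ removes the logarithms. For $n$ of order $\tau$ its left side is at most $Cn/m$. In particular $\E\,o^2\le C\tau$.

Now put $X_k(s)=-\xi_k(\tau s)/\ell$. With $f=0$, (\ref{co}) bounds the mean gaps between these curves. Next take $n=S\tau$, and let $f$ be $A$ times the indicator of an event. This bounds the probability of the event by
$$
\big(C_KS+\log(1+e^Ap)\big)/A,
$$
where $p$ is the largest probability of its $r^3$-neighbourhood for free walks. As $A$ is arbitrary, events which are uniformly unlikely for free walks are unlikely for the steps.

One such event is a large modulus of continuity. So the curves are tight modulo a common constant. Another is that two curves come within $\eta'$ of each other in the middle third of an interval, without crossing by more than $\eta'$ in that interval. For Brownian motions this has probability $O(\eta')$, whatever the starting points. Since the steps are ordered by (\ref{sp}), every limit consists of strictly ordered curves.

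Fix $K$ and a bounded interval of $s$. With probability tending to one, the first $K+1$ steps stay more than $r^3$ apart on a neighbourhood of it. By Proposition \ref{p3} the first $K$ are then thin chains. Remove the part of each between its first and last cuts in the interval. The remainder of $\Gamma$ determines all the other step positions to within $Cr$. Away from the ends of the interval it lies to the right of $\xi_{K+1}-Cr$.

Given the remainder, the removed chains are independent bridges of the free walk, weighted by $\exp(h\sum y_k(t)+o(1))$. They are conditioned to be thin, to be in order, and to keep a distance $r^2$ from each other and from the rest of $\Gamma$ in each slice. These conditions also make the decomposition unique. Bridges of the free walk converge to Brownian bridges, uniformly for displacements $O(\sqrt\tau)$; this is the usual consequence of the local limit theorem, as in \cite{GI05}. For strictly ordered boundary data the limiting constraint has positive probability and a null boundary. So the conditional laws converge, and (\ref{sc}) fixes their parameters.

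\begin{prop}\label{p5}
The curves $(X_k)_{k\ge1}$ are tight modulo a common constant. Every limit is stationary and strictly ordered, and has gaps of finite mean. Given everything else, the first $K$ curves on an interval are Brownian bridges of variance $2$ per unit time, weighted by $\exp(-\sum_k\int X_k\,ds)$ and conditioned not to meet each other or $X_{K+1}$. The average $\bar X$ of any $m$ of the curves satisfies
\begin{equation}\label{av}
\E\sup_{|s|\le S}|\bar X(s)-\bar X(0)|^2\le CS/m .
\end{equation}
\end{prop}

It remains to identify the limit. The weight $\exp(-\int X_k)$ is removed by subtracting $s^2$. Thus $X_k(s)-s^2$ has the Brownian Gibbs property modulo constants, while $\A_k(s)-s^2$ has this property outright \cite{CH14}. In our normalization, the theorem of Aggarwal and Huang \cite{AH23} reads as follows. Suppose that $(X_k(s)-s^2)_{k\ge1}$ has the Brownian Gibbs property, and that for every $\eta'>0$ there is a $C'$ such that $\PP(|X_1(s)|\le\eta's^2+C')\ge1-\eta'$ for all $s$. Then $X$ is distributed as $\A$ plus an independent random affine function.

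To use this we must fix the common constant without spoiling the Gibbs property, so we cannot simply set $X_1(0)=0$. We will centre on a deep curve instead. Put $g_j=(3\pi j/2)^{2/3}$ and $S=\sqrt{2g_K}$, and define
$$
\Omega_K=\sup_{|s|\le2S}|X_K(s)-X_K(0)|,\qquad
\Delta^\pm(s)=\max_{j\le K}\pm\big(X_j(s)-X_K(s)+g_j-g_K\big)\ge0 .
$$
The curve $X_K$ lies between the averages of the $n=\lceil K^{1/3}\rceil$ curves on either side of it. So by (\ref{av})
\begin{equation}\label{om}
\Omega_K\le X_{K-n}(0)-X_{K+n}(0)+\Omega',\qquad\E\,\Omega'\le C .
\end{equation}

We need two facts about $\A$. The number of points $\A_j(0)$ above $-y$ is a sum of independent Bernoulli variables, with mean $\frac2{3\pi}y^{3/2}+O(1)$ and variance $O(\log y)$ for large $y$ \cite{So00}. Bernstein's inequality and the upper tail of $\A_1(0)$ then give $\E\sup_j|\A_j(0)+g_j|<\infty$, and $\A_j(0)+g_j\to0$ in probability. Secondly, $\A$ satisfies (\ref{av}), because it is the limit of the reversible stationary Dyson process, to which the forward-backward decomposition applies. Hence (\ref{om}) gives $\E\sup_{|s|\le2S}|\A_K(s)+g_K|\le C$.

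We compare $X$ with rescaled copies of $\A$ on $[-S,S]$. For either sign, let $l(s)$ be the linear function which agrees with $\Delta^\pm$ at both ends of this interval. Put $m=\frac12\min\{l(0),S^2\}$ and $\theta^3=1\mp m/S^2$. With $\A$ independent of $X$, define
$$
Y_j(s)=\theta^{-1}\big(\A_j(\theta^2s)+g_K\big)\pm\big(l(s)-m(1-s^2/S^2)+\Omega_K+2R\big).
$$
Here $R$ is the maximum of $|\A_j(\theta^2s)+g_j|$ over $j\le K$, $|s|=S$ and over $j=K$, $|s|\le S$, so that $\E R\le C$. The choice of $\theta$ gives the first $K-1$ curves of $Y$ the same conditional specification as those of $X$.

Since $l(s)\ge m(1-s^2/S^2)$, the boundary data of $Y$ lie above those of $X$ for the upper sign, and below them for the lower sign. Non-intersecting Brownian bridges are monotone in their boundary data \cite[Lemmas 2.6 and 2.7]{CH14}, so the curves can be coupled in the same order. Evaluate at $s=0$, and note that $|\theta^{-1}-1|g_K\le m/2$. This gives
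$$
\E\Delta^\pm(0)\le\E\,l(0)-\tfrac12\E\,m+\E\,\Omega_K+C .
$$
By stationarity $\E\,l(0)=\E\Delta^\pm(0)$, and this is finite. These terms cancel, leaving
\begin{equation}\label{de}
\E\min\{\Delta^\pm(0),S^2\}\le C(1+\E\,\Omega_K).
\end{equation}

We use (\ref{de}) twice. First, (\ref{av}) gives $\E\,\Omega_K^2\le CK^{1/3}$. Then (\ref{de}) with $K=3N$ shows that $X_1(0)-X_{3N}(0)\le CN^{2/3}$ outside an event of probability $CN^{-1/2}$. Outside this event, the average of $X_{K-n}(0)-X_{K+n}(0)$ over $N\le K\le2N$ is at most $C$. By the Cauchy--Schwarz inequality the event itself contributes $O(N^{-1/12})$ to $\E\,\Omega_K$. So by (\ref{om}), $\E\,\Omega_K$ is bounded along a sequence $K\to\infty$.

Second, along this sequence (\ref{de}) shows that the ensembles $X-X_K(0)-g_K$ are tight. Their first $K-1$ curves have the Gibbs property outright, so any limit has it for all curves. Such a limit equals $X$ in law modulo a constant, and (\ref{av}) verifies the remaining hypothesis of \cite{AH23}. The affine function has zero slope, since $(X_1(s)-X_1(0))/s\to0$ in probability. All limits in Proposition \ref{p5} therefore coincide, and we have our main result.

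\begin{prop}\label{p6}
Let $a\ge a_0$ and $\beta\ge\beta_0(a)$ be fixed. As $L\to\infty$ the convergence (\ref{main}) holds in distribution, locally uniformly in $s$ and jointly in $k$, with $c_1$ and $c_2$ determined by (\ref{sc}). Consequently the terrace widths $(\xi_{k+1}-\xi_k)/(c_1L^{1/3})$ converge jointly to the gaps between the eigenvalues at the soft edge of the GUE, and
$$
\lim_{K\to\infty}\lim_{L\to\infty}\PP\Big(\frac{\xi_K(0)-\xi_1(0)}{c_1L^{1/3}}-\Big(\frac{3\pi K}2\Big)^{2/3}\le y\Big)=F_2(y),
$$
where $F_2$ is the GUE Tracy--Widom distribution.
\end{prop}

Regarding the physical content of Proposition \ref{p6}, the amplitude $\ell=(D/2h)^{1/3}$ involves only the diffusivity $D$ of an isolated step and the difference $h$ between the bulk pressures. The interactions between steps leave no trace at the facet boundary. If one keeps only monotone profiles and single kinks, the risers become the random turns walkers of \cite{Fo99}, with the packed configuration representing the sharp wedge. The exponent $1/3$ and the Airy kernel found there thus persist in the full Ising model.

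Our statement differs in two respects from the conjecture as formulated in \cite{FS23}. We treat a straight crystal edge along a lattice axis, held by a field, rather than a droplet of prescribed volume; translation invariance along the edge is used in (\ref{ho}) and (\ref{lz}). Also, the facet boundary is located relative to the other steps, or to its own position at another time. We have not proved that a deterministic centring suffices on the scale $L^{1/3}$.

{\small
\begin{thebibliography}{99}
\bibitem{Fi84} M.E. Fisher, Walks, walls, wetting, and melting, J. Stat. Phys. {\bf 34} (1984) 667.
\bibitem{Fo99} P.J. Forrester, Random walks and random permutations, arXiv:math/9907037.
\bibitem{FS03} P.L. Ferrari and H. Spohn, Step fluctuations for a faceted crystal, J. Stat. Phys. {\bf 113} (2003) 1.
\bibitem{FPS04} P.L. Ferrari, M. Pr\"ahofer and H. Spohn, Fluctuations of an atomic ledge bordering a crystalline facet, Phys. Rev. E {\bf 69} (2004) 035102.
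\bibitem{FS23} P.L. Ferrari and S. Shlosman, The Airy$_2$ process and the 3D Ising model, arXiv:2209.14047.
\bibitem{IVW18} D. Ioffe, Y. Velenik and V. Wachtel, Dyson Ferrari--Spohn diffusions and ordered walks under area tilts, Probab. Theory Relat. Fields {\bf 170} (2018) 11.
\bibitem{DS25} E. Dimitrov and C. Serio, Uniform convergence of Dyson Ferrari--Spohn diffusions to the Airy line ensemble, Ann. Inst. H. Poincar\'e Probab. Statist. {\bf 61} (2025).
\bibitem{Li26} Y. Liao, The Airy line ensemble at the edge of uniform alternating sign matrices, arXiv:2609.20603.
\bibitem{GMRT26} A. Giuliani, V. Mastropietro, B. Renzi and F. Toninelli, Rough-to-frozen transition in non-integrable dimer models, arXiv:2611.05516.
\bibitem{LL26} B. Laslier and E. Lubetzky, GFF for 3D Ising interfaces in three moves of Tetris, arXiv:2611.16943.
\bibitem{PS02} M. Pr\"ahofer and H. Spohn, Scale invariance of the PNG droplet and the Airy process, J. Stat. Phys. {\bf 108} (2002) 1071.
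\bibitem{CH14} I. Corwin and A. Hammond, Brownian Gibbs property for Airy line ensembles, Invent. Math. {\bf 195} (2014) 441.
\bibitem{FV17} S. Friedli and Y. Velenik, {\it Statistical Mechanics of Lattice Systems}, Cambridge University Press, 2017.
\bibitem{KP86} R. Koteck\'y and D. Preiss, Cluster expansion for abstract polymer models, Commun. Math. Phys. {\bf 103} (1986) 491.
\bibitem{FILS78} J. Fr\"ohlich, R. Israel, E.H. Lieb and B. Simon, Phase transitions and reflection positivity I, Commun. Math. Phys. {\bf 62} (1978) 1.
\bibitem{AD78} R. Ahlswede and D.E. Daykin, An inequality for the weights of two families of sets, their unions and intersections, Z. Wahrsch. Verw. Gebiete {\bf 43} (1978) 183.
\bibitem{CGGK93} J.T. Cox, A. Gandolfi, P.S. Griffin and H. Kesten, Greedy lattice animals I, Ann. Appl. Probab. {\bf 3} (1993) 1151.
\bibitem{Do72} R.L. Dobrushin, Gibbs state describing coexistence of phases for a three-dimensional Ising model, Theory Probab. Appl. {\bf 17} (1972) 582.
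\bibitem{HKZ88} P. Holick\'y, R. Koteck\'y and M. Zahradn\'{\i}k, Rigid interfaces for lattice models at low temperatures, J. Stat. Phys. {\bf 50} (1988) 755.
\bibitem{MS95} S. Miracle-Sol\'e, Surface tension, step free energy, and facets in the equilibrium crystal, J. Stat. Phys. {\bf 79} (1995) 183.
\bibitem{DKS92} R. Dobrushin, R. Koteck\'y and S. Shlosman, {\it Wulff Construction: A Global Shape from Local Interaction}, American Mathematical Society, 1992.
\bibitem{Sh05} S. Sheffield, Random surfaces, Ast\'erisque {\bf 304} (2005).
\bibitem{BEF86} J. Bricmont, A. El Mellouki and J. Fr\"ohlich, Random surfaces in statistical mechanics: roughening, rounding, wetting, J. Stat. Phys. {\bf 42} (1986) 743.
\bibitem{LZ88} T.J. Lyons and W. Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, Ast\'erisque {\bf 157--158} (1988) 249.
\bibitem{NPSS06} A. Naor, Y. Peres, O. Schramm and S. Sheffield, Markov chains in smooth Banach spaces and Gromov-hyperbolic metric spaces, Duke Math. J. {\bf 134} (2006) 165.
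\bibitem{GI05} L. Greenberg and D. Ioffe, On an invariance principle for phase separation lines, Ann. Inst. H. Poincar\'e Probab. Statist. {\bf 41} (2005) 871.
\bibitem{AH23} A. Aggarwal and J. Huang, Strong characterization for the Airy line ensemble, arXiv:2308.11908.
\bibitem{So00} A. Soshnikov, Gaussian fluctuation for the number of particles in Airy, Bessel, sine, and other determinantal random point fields, J. Stat. Phys. {\bf 100} (2000) 491.
\end{thebibliography}
}

\end{document}
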